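# The second moment method is always sharp: minimax testing for arbitrary cones and sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Minimax lower bounds for testing are usually proved by choosing priors and bounding the second moment of the likelihood ratio. We prove that in the Gaussian sequence model this method always gives the right answer. For arbitrary null and alternative sets, if the second moment is at least $M$ for all priors, then with $\lambda>2$ times as much data some test has risk at most $M^{-(1-2/\lambda)}$. The factor 2 is optimal.

Consequently, the minimax testing radius of every cone is determined, within a factor $\sqrt8$, by a functional of pairwise inner products. This solves a problem of Wei, Wainwright and Guntuboyina, and removes all regularity assumptions from a recent minimax theorem of Abdalla, Paouris and Vershynin. We also obtain covering characterizations of the radius, tests from large low-degree likelihood ratios, an extension to i.i.d. samples, and the sharp rate for testing an orthant null.

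## 1. Introduction

We observe $Y\sim P^s_\theta=N(\sqrt s\,\theta,I_d)$. Here $s$ is the sample size, or $1/\sigma^2$ if the noise level is $\sigma$. For nonempty $T_0,T_1\subset\mathbb R^d$, the minimax risk is
$$\mathcal R(s)=\inf_{\varphi:\mathbb R^d\to[0,1]}\Big\{\sup_{\theta\in T_0}\mathbb E^s_\theta\varphi+\sup_{\theta\in T_1}\mathbb E^s_\theta(1-\varphi)\Big\}.$$
Let $p_\pi$ be the density of $Y$ when $\theta\sim\pi$. Define
$$M(s)=\inf_{\pi_0,\pi_1}\int \frac{p_{\pi_1}^2}{p_{\pi_0}},$$
where $\pi_i$ ranges over finitely supported priors on $T_i$. If $T_0=\{0\}$, the integral equals $\mathbb E\,e^{s\langle\theta,\theta'\rangle}$ for independent $\theta,\theta'\sim\pi_1$. The classical second moment, or $\chi^2$, method [IS, Ba] gives
$$\mathcal R(s)\ \ge\ \max\Big\{1-\tfrac12\sqrt{M(s)-1},\ \min\{\tfrac12,\,1/M(s)\}\Big\}.\tag{1}$$
This paper proves a converse to (1).

### 1.1 Previous results

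Wei, Wainwright and Guntuboyina [WWG] determined the radius at which the generalized likelihood ratio test distinguishes $0$ from a convex cone. They showed that this test can be far from optimal. Their general lower bound can also be far from the truth: for the orthant it gives a squared radius of order $\sigma^2$ instead of $\sigma^2\sqrt d$. They asked for a lower bound that is sharp for all cones.

Matching bounds are known for special families. These include ellipsoids and sparse vectors [IS, Ba], various combinatorial classes [ABDL], and quadratically convex orthosymmetric sets [LN]. Jia and Polyanskiy [JP] point out that testing, unlike estimation, has no general theory of rates. They set a characterization of metric entropy type as a long-term goal.

The most general result we know is due to Abdalla, Paouris and Vershynin [APV]. For $T\subset S^{d-1}$ and independent $x,x'\sim\pi$, they define
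$$\kappa(T)=\inf_{\pi\text{ on }T}\ \sup_{k\ge1}\Big(\frac{\mathbb E|\langle x,x'\rangle|^k}{k!}\Big)^{1/k}.$$
They prove that the squared radius is at least $c\sigma^2/\kappa(T)$. They prove a matching upper bound under a regularity condition, which ensures that a test counting large coordinates in a fixed basis succeeds. They leave a geometric characterization of $\kappa(T)$ open.

The obstacle to a general converse is that a second moment can be large because of rare events. For the same reason, a large low-degree likelihood ratio [KWB] does not by itself provide a test. In several spiked models, the second moment threshold is known to miss the true one by a factor $\sqrt2$ in amplitude [PWB].

### 1.2 The main theorem

**Theorem 1.** *Let $T_0,T_1\subset\mathbb R^d$ be arbitrary nonempty sets, and let $s>0$.*

*(a) For every $\lambda>2$,*
$$\mathcal R(\lambda s)\le M(s)^{-(1-2/\lambda)}.$$

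*(b) For every integer $k\ge1$, $\ \mathcal R(8ks)\le M(s)^{-k}$.*

*(c) The constant 8 in (b) cannot be decreased. The exponent in (a) cannot be increased for any $\lambda\in(2,4]$. For every $\lambda<2$ there is a sequence of problems with $M(s)\to\infty$ and $\mathcal R(\lambda s)\to1$.*

Together with (1), this shows that for every $\delta\le1/2$ the second moment method finds the sample size needed for risk $\delta$ within a factor 8. It finds the thresholds for both consistent and nontrivial detection within a factor 2, that is, $\sqrt2$ in amplitude. No convexity or symmetry is assumed, and the null may be composite.

### 1.3 The radius of an arbitrary cone

For nonempty $T\subset S^{d-1}$, put
$$M_T(s)=\inf_{\pi\text{ on }T}\mathbb E\,e^{s\langle x,x'\rangle}.$$
Let $s_\delta(T)$ be the unique solution of $M_T(s)=1/\delta$, and write $s_*=s_{1/2}$.

We also use two functionals that involve no priors. For nonempty $S\subset S^{d-1}$, let
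$$w_k(S)=\operatorname{dist}\big(0,\operatorname{conv}\{x^{\otimes k}:x\in S\}\big)^{2/k}.$$
For example, a cap of half-angle $\alpha<\pi/2$ has $w_1=\cos^2\alpha$, and the unit sphere of an $m$-dimensional subspace has $w_2=m^{-1/2}$. Let $N(S,t)$ be the largest number of points of $S$ whose pairwise inner products are at most $t$ in absolute value. Define
$$W(T)=\inf_{T=\bigcup_{k\ge1}S_k}\ \sup_k\frac{k}{w_k(S_k)},\qquad 
\Gamma(T)=\inf_{T=\bigcup_{j\ge1}S_j}\ \sup_j\,2^j\log\big(2N(S_j,2^{-j})\big).$$
Empty pieces are omitted from the suprema.

**Theorem 2.** *Observe $Y\sim N(\theta,\sigma^2I_d)$ and test $\theta=0$ against $\theta\in\Theta$, where*
$$\varepsilon T\subset\Theta\subset\{tx:t\ge\varepsilon,\ x\in T\}.$$

*(a) Let $0<\delta\le1/2$. The minimax risk exceeds $\delta$ if $\varepsilon^2<\sigma^2s_\delta(T)$. It is at most $\delta$ if $\varepsilon^2\ge8\sigma^2s_\delta(T)$, and this is achieved by a test based on the explicit Bayes factor (5).*

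*(b) With universal constants, $s_*(T)\asymp1/\kappa(T)\asymp W(T)$. Moreover, $s_*\le s_\delta\le s_*\log_2(1/\delta)$.*

*(c) $\ s_*/4\le\Gamma(T)\le44\,s_*\log(44\,s_*)$.*

In particular, for every cone $K\neq\{0\}$, the minimax radius of [WWG] satisfies
$$\sigma^2s_\delta(K\cap S^{d-1})\ \le\ \varepsilon^2_{\rm OPT}(\{0\},K;\delta)\ \le\ 8\,\sigma^2s_\delta(K\cap S^{d-1}).$$
If the null is a subspace $C_1$ of a convex cone $C_2$, the same holds with $K=C_2\cap C_1^\perp$. Indeed $C_2=C_1\oplus K$, and one can project the data onto $C_1^\perp$.

Theorem 2 has three further consequences.

- The lower bound of [APV] is sharp for every $T$, and $W$ characterizes $\kappa$ geometrically.
- For any convex set $K\ni0$, the theorem applies to $\Theta=\{\theta\in K:|\theta|\ge\varepsilon\}$ with $T=\varepsilon^{-1}K\cap S^{d-1}$. Part (c) then gives a characterization of the type sought in [JP], up to one logarithm.
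- If $T'\subset S^{d'-1}$ is the image of $T$ under a 1-Lipschitz map, then $M_{T'}\ge M_T$. So the radius of $T'$ is at most $\sqrt8$ times that of $T$.

### 1.4 Fixed priors and low-degree polynomials

Let the null be $\theta=0$, and let $\pi$ be a compactly supported prior. For $D\in\mathbb N\cup\{\infty\}$, put
$$\exp_D(z)=\sum_{k\le D}\frac{z^k}{k!},\qquad A_D(\pi)=\mathbb E\exp_D(s\langle\theta,\theta'\rangle).$$
This is the squared norm of the degree-$D$ likelihood ratio [KWB]. Its boundedness is widely used as evidence that testing is computationally hard. We show that its divergence yields a test.

**Theorem 3.** *Let $\lambda>2$.*

*(a) Suppose $\pi$ is uniform on an orbit of a compact subgroup of $O(d)$, and put $\tau=A_D(\pi)^{1-2/\lambda}$. There is a statistic $h$ such that, at sample size $\lambda s$, both errors of the test $\mathbf 1\{h\ge\tau\}$ are at most $1/\tau$. If $D<\infty$, then $h$ is a polynomial of degree at most $2D$.*

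*(b) For general $\pi$ and $0<\eta<1$, let $A_{D,\eta}$ be the minimum of $A_D(\nu)$ over probability measures $\nu\le\pi/\eta$. Then (a) holds with $A_{D,\eta}$ in place of $A_D(\pi)$, except that the type II error, averaged over $\pi$, is at most $\eta+1/\tau$. Conversely, at sample size $s$ the two errors of any test sum to at least $\eta\min\{1/2,1/A_{\infty,\eta}\}$.*

Part (a) covers spiked matrices and tensors with spherical or Rademacher spikes, planted submatrices, and a planted copy of any graph in Gaussian noise. In all such models, the factor $\sqrt2$ seen in [PWB] is the largest possible gap.

### 1.5 Independent samples and an orthant null

Let $P_0$ be a probability measure on any measurable space. Let $\mathcal P$ be any nonempty class of probability measures with $dP/dP_0\le B$, where $B$ is an integer. Put $u_P=dP/dP_0-1$ and
$$s_*=\inf\Big\{s>0:\ \inf_{\pi\text{ on }\mathcal P}\mathbb E\exp\big(s\langle u_P,u_{P'}\rangle_{L^2(P_0)}\big)\ge2\Big\},$$
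where $\pi$ is again finitely supported.

**Theorem 4.** *For $0<\delta\le1/2$, the number $n_\delta$ of i.i.d. samples needed to test $P_0$ against $\mathcal P$ with risk at most $\delta$ satisfies*
$$s_*\le n_\delta\le C\,B\,\lceil s_*\rceil\log(1/\delta),$$
*where $C$ is universal. The linear dependence on $B$ is optimal.*

Our last result applies Theorem 1 to a composite null. For testing $\theta\in(-\infty,0]^d$ against all $\theta$ at distance at least $\varepsilon$ from this orthant, Blanchard, Carpentier and Gutzeit [BCG, §3] proved that the minimax radius at risk $\delta\le1/2$ satisfies
$$c_\delta\,\sigma^2d/(\log d)^3\le\varepsilon_\delta^2\le C_\delta\,\sigma^2d\qquad(d\ge42).$$

**Theorem 5.** *For $d\ge10^4$, $\ \varepsilon_\delta^2\asymp_\delta\sigma^2d/(\log d)^3$.*

The pair $C_1=(-\infty,0]^d$, $C_2=\mathbb R^d$ is non-oblique in the sense of [WWG]. Yet the pair $(\{0\},C_2\cap C_1^*)$, with $C_1^*$ the polar cone, has squared radius of order $\sigma^2\sqrt d$. So the reduction to a simple null used in [WWG] does not preserve the radius in general. Composite nulls need the full generality of Theorem 1.

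### 1.6 The method and its sources

Convex duality turns a large $M(s)$ into a statistic with a small second moment under the null and a large mean under every alternative. We square this statistic and smooth it with Gaussian noise. Borell's reverse hypercontractive inequality, applied separately under each fixed $\theta$, shows that the result is large with high probability. No variance bound under the alternative is needed.

Reverse hypercontractivity was applied to tests by Liu, van Handel and Verdú [LHV] to prove strong converses. Nagda and Wein [NW] use noise to amplify weak tests, under two model-specific hypotheses. Lemma 8 is a case of a result of Mossel, Oleszkiewicz and Sen [MOS]. Theorem 2 is similar in spirit to Lyons's capacity criterion for percolation on trees [Ly].

## 2. Proof of Theorem 1

We first recall the proof of (1). Let $L=dP_1/dP_0$ for two probability measures, with $Q=\mathbb E_0L^2<\infty$. Let a test $\varphi$ have type I error $a$ and type II error $b$. Then
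$$1-a-b=\operatorname{Cov}_0(L,\varphi)\le\tfrac12\sqrt{Q-1}.$$
Also $(1-b)^2\le Qa$ by Cauchy–Schwarz. If $\delta=a+b\le1/2$, then $a>0$ and
$$a=\delta-b\le(1-2b)\delta\le Qa\delta,$$
so $\delta\ge1/Q$. Applying these bounds to mixtures gives (1).

### 2.1 Duality

Call a measurable function $f$ a **certificate of value $M$** at sample size $s$ if
$$\mathbb E^s_\theta f^2\le1\quad\text{for all }\theta\in T_0,\qquad \mathbb E^s_\theta f\ge\sqrt M\quad\text{for all }\theta\in T_1.$$

**Lemma 6.** *There is a certificate of value $M(s)$, and none of larger value.*

*Proof.* For any certificate and any priors, Cauchy–Schwarz gives
$$M\le\Big(\int fp_{\pi_1}\Big)^2\le\int\frac{p_{\pi_1}^2}{p_{\pi_0}}\cdot\int f^2p_{\pi_0}\le\int\frac{p_{\pi_1}^2}{p_{\pi_0}}.$$
Hence $M\le M(s)$.

For existence, suppose first that $T_0$ and $T_1$ are finite. The ratio of any two mixtures of the Gaussian densities involved is then at most $Ce^{C|y|}$, for a fixed $C$. So $\int p_{\pi_1}^2/p_{\pi_0}$ is continuous in the priors, and it can be differentiated along segments under the integral sign.

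Take a minimizing pair, with value $Q$ and likelihood ratio $L=p_{\pi_1}/p_{\pi_0}$.

- Moving $\pi_1$ toward the point mass at $\theta\in T_1$ gives derivative $2(\mathbb E^s_\theta L-Q)$.
- Moving $\pi_0$ toward the point mass at $\theta\in T_0$ gives derivative $Q-\mathbb E^s_\theta L^2$.

Both derivatives are nonnegative. Thus $L/\sqrt Q$ is a certificate of value $Q$.

In general, fix $\theta_0\in T_0$. For finite $S_0\subset T_0$ containing $\theta_0$ and finite nonempty $S_1\subset T_1$, consider the certificates of value $M(s)$ for $(S_0,S_1)$. They form a nonempty convex subset of the unit ball of $L^2(P^s_{\theta_0})$. This set is norm closed, by Fatou's lemma and because $dP^s_\theta/dP^s_{\theta_0}\in L^2(P^s_{\theta_0})$. It is therefore weakly compact. These sets have the finite intersection property, so some $f$ lies in all of them. ∎

### 2.2 From a certificate to a test

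Let $g\sim N(0,I_d)$, and define
$$\mathsf N_\rho G(z)=\mathbb E\,G\big(\rho z+\sqrt{1-\rho^2}\,g\big),\qquad \|G\|_p=(\mathbb E\,G(g)^p)^{1/p}.$$
We use the following theorem.

**Reverse hypercontractivity (Borell [Bo]).** *If $G\ge0$ is measurable, $q<p<1$ are nonzero, and $0\le\rho\le\sqrt{(1-p)/(1-q)}$, then $\|\mathsf N_\rho G\|_q\ge\|G\|_p$.*

**Proposition 7.** *Let $f$ be a certificate of value $M\ge1$ at sample size $s$, and let $\lambda>2$. Put*
$$h=\mathsf N_{1/\sqrt\lambda}(f^2),\qquad \beta=2/\lambda,\qquad\tau=M^{1-\beta}.$$
*At sample size $\lambda s$, the test $\mathbf 1\{h\ge\tau\}$ has both errors at most $1/\tau$. The test $\varphi=\min\{1,(1-\beta)h/\tau\}$ has total risk at most $1/\tau$.*

*Proof.* Fix $\theta$ and write $Y=\sqrt{\lambda s}\,\theta+z$, with $z$ standard Gaussian. Put $\rho=\lambda^{-1/2}$ and $G(x)=f(\sqrt s\,\theta+x)^2$. Then $h(Y)=\mathsf N_\rho G(z)$.

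If $\theta\in T_0$, this gives
$$\mathbb E^{\lambda s}_\theta h=\mathbb E^s_\theta f^2\le1.\tag{2}$$

Now let $\theta\in T_1$. Put $r=\lambda/2-1=(1-\beta)/\beta$, and take $p=1/2$, $q=-r$. Then $(1-p)/(1-q)=1/\lambda=\rho^2$. Borell's inequality gives
$$\|\mathsf N_\rho G\|_{-r}\ge\|G\|_{1/2}=(\mathbb E^s_\theta|f|)^2\ge M.$$
Therefore
$$\mathbb E^{\lambda s}_\theta(h/\tau)^{-r}\le(\tau/M)^r=1/\tau.\tag{3}$$

The first claim follows from (2), (3) and Markov's inequality. For the second, the weighted AM–GM inequality gives $(1-\beta)x+\beta x^{-r}\ge1$ for $x>0$. Hence $1-\varphi\le\beta(h/\tau)^{-r}$. By (2) and (3), the two errors of $\varphi$ are at most $(1-\beta)/\tau$ and $\beta/\tau$. ∎

Lemma 6 and Proposition 7 prove Theorem 1(a).

### 2.3 Proof of (b)

We claim that $M(ks)\ge M(s)^k$ for every integer $k\ge1$.

Given $Y\sim P^{ks}_\theta$, draw independent standard Gaussian vectors $g_2,\dots,g_k$. Apply to $(Y,g_2,\dots,g_k)$ an orthogonal $k\times k$ matrix whose first column has all entries $k^{-1/2}$. This produces independent $Y_1,\dots,Y_k\sim P^s_\theta$.

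If $f$ is a certificate of value $M(s)$, then by Jensen's inequality $\mathbb E[\prod_if(Y_i)\mid Y]$ is a certificate of value $M(s)^k$ at sample size $ks$. Lemma 6 proves the claim. Part (a) with $\lambda=4$ now gives
$$\mathcal R(8ks)\le M(2ks)^{-1/2}\le M(s)^{-k}.$$

### 2.4 Proof of (c)

For $T_0=\{0\}$ and $T_1=\{1\}$ in $\mathbb R$, we have $M(s)=e^s$. As $s\to\infty$,
$$\mathcal R(\lambda s)=2\Phi(-\sqrt{\lambda s}/2)=e^{-(\lambda/8+o(1))s}.$$
So the constant 8 is optimal, and so is the exponent at $\lambda=4$.

Next take $T_0=\{0\}$, $T_1=\{e_1,\dots,e_d\}$ and $s=a\log d$, with $a>1$ fixed and $d\to\infty$. Then
$$M(s)=1+(e^s-1)/d=d^{a-1+o(1)}.$$
Put $b=\lambda a$, $\mu=\sqrt{b\log d}$ and $L=d^{-1}\sum_ie^{\mu Y_i-\mu^2/2}$. The uniform prior gives $\mathcal R(\lambda s)\ge\mathbb E_0\min\{1,L\}$.

If $2<\lambda<4$, choose $a=2/(4-\lambda)$. We have $L\ge1$ whenever some $Y_i\ge\mu/2+(\log d)/\mu$. This event has null probability $d^{-(b-2)^2/(8b)+o(1)}$, and
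$$\frac{(b-2)^2}{8b}=(a-1)\Big(1-\frac2\lambda\Big).$$
So the exponent in (a) is attained.

If $\lambda<2$, choose $a>1$ and $p\in(1,2)$ with $pb<2$. The von Bahr–Esseen inequality states that $\mathbb E|\sum\xi_i|^p\le2\sum\mathbb E|\xi_i|^p$ for independent centered $\xi_i$. It gives
$$\mathbb E_0|L-1|^p\le4d^{1-p}e^{p(p-1)\mu^2/2}=4d^{(p-1)(pb/2-1)}\to0.$$
Hence $\mathcal R(\lambda s)\to1$, although $M(s)\to\infty$. ∎

## 3. Proof of Theorem 2

Write $V=\langle x,x'\rangle$ for independent $x,x'\sim\pi$. Every moment $\mathbb EV^k=|\mathbb E\,x^{\otimes k}|^2$ is nonnegative. Hence
$$\mathbb E\,e^{s|V|}\le\mathbb E\,e^{sV}+\mathbb E\,e^{-sV}\le2\,\mathbb E\,e^{sV}.\tag{4}$$
Since $\mathbb EV^2\ge1/d$, we also have $M_T(s)>1$ for $s>0$.

The function $\log M_T$ is 1-Lipschitz and vanishes at $0$. Jensen's inequality gives $M_T(ts)\ge M_T(s)^t$ for $t\ge1$. So $M_T$ increases strictly from $1$ to $\infty$. Thus $s_\delta$ is well defined, and $s_*\le s_\delta\le s_*\log_2(1/\delta)$.

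By weak approximation, neither $M_T$ nor $\kappa$ changes if we allow all Borel priors on the compact set $\overline T$. Among these, let $\nu$ attain $M_T(s)$, and put
$$U(\theta)=\int e^{s\langle\theta,x\rangle}\,d\nu(x).$$
Moving $\nu$ toward a point mass shows that $U(x)\ge M_T(s)$ for every $x\in T$.

### Part (a)

The lower bound is (1), applied to the alternative $\varepsilon T$.

For the upper bound, rescale so that $\sigma=1$, and take $s=2s_\delta$. Then $M:=M_T(s)\ge\delta^{-2}$. Since $\varepsilon^2\ge4s$, every alternative mean has the form $\sqrt{4s}\,tx$ with $t\ge1$ and $x\in T$. Let
$$\ell_v(y)=e^{\langle v,y\rangle-|v|^2/2},\qquad f=M^{-1/2}\int\ell_{\sqrt s\,x}\,d\nu(x).$$
Then $\mathbb E_0f^2=1$. By Jensen's inequality,
$$\mathbb E^s_{tx}f=M^{-1/2}U(tx)\ge M^{-1/2}U(x)^t\ge\sqrt M.$$
So $f$ is a certificate of value $M$. Proposition 7 with $\lambda=4$ gives a test of risk at most $M^{-1/2}\le\delta$.

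Since $\ell_u\ell_v=e^{\langle u,v\rangle}\ell_{u+v}$ and $\mathsf N_\rho\ell_v=\ell_{\rho v}$, its statistic is
$$h(y)=\frac1M\iint e^{s\langle x,x'\rangle}\,\ell_{\sqrt s\,(x+x')/2}(y)\,d\nu(x)\,d\nu(x').\tag{5}$$
This is the Bayes factor for the following prior: draw a pair from $\nu\otimes\nu$ tilted by $e^{s\langle x,x'\rangle}$, and take $\sqrt s$ times its midpoint.

### Part (b)

We prove
$$\frac1{2\kappa}\le s_*\le\frac4\kappa,\qquad\frac1\kappa\le4W,\qquad W\le4e\,s_*.$$

If a prior has $\mathbb E|V|^k\le k!\,u^k$ for all $k$, then $\mathbb E\,e^{V/(2u)}\le2$. This gives $s_*\ge1/(2\kappa)$.

Now take $\nu$ at $s=s_*$. By (4), $s_*^k\,\mathbb E|V|^k/k!\le4$ for all $k$. This gives $\kappa\le4/s_*$.

Next, let $T=\bigcup S_k$ with $w_k(S_k)\ge k/G$ for all nonempty pieces. Any finitely supported prior $\pi$ has $\pi(S_k)\ge2^{-k}$ for some $k$. Conditioning on $x,x'\in S_k$ gives
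$$\mathbb E|V|^k\ge4^{-k}w_k(S_k)^k\ge k!\,(4G)^{-k}.$$
Hence $1/\kappa\le4W$.

Finally, take $\nu$ at $s=s_*$ again, and put $m_k=\int x^{\otimes k}d\nu$. Expanding $M_T(s)=2$ and $U(x)\ge2$ gives
$$\sum_{k\ge1}\frac{s^k}{k!}|m_k|^2=1,\qquad\sum_{k\ge1}\frac{s^k}{k!}\langle m_k,x^{\otimes k}\rangle\ge1\quad(x\in T).$$
So $T$ is covered by the sets
$$S_k=\Big\{x\in T:\ \frac{s^k}{k!}\langle m_k,x^{\otimes k}\rangle\ge2^{-k}\Big\}.$$
Since $|m_k|^2\le k!/s^k$, every point of $\operatorname{conv}\{x^{\otimes k}:x\in S_k\}$ has norm at least $2^{-k}(k!/s^k)^{1/2}$. Therefore
$$w_k(S_k)\ge\frac{(k!)^{1/k}}{4s_*}\ge\frac k\Lambda,\qquad\text{where }\Lambda=4e\,s_*.\tag{6}$$
This proves $W\le4e\,s_*$.

### Part (c)

*Upper bound on $\Gamma$.* Use the cover in (6). Since $w_k\le1$, a nonempty $S_k$ has $k\le\Lambda$. For such $k$, define $j(k)\ge1$ by
$$\frac k{4\Lambda}<2^{-j(k)}\le\frac k{2\Lambda}.$$
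Suppose $x_1,\dots,x_N\in S_k$ have pairwise inner products at most $2^{-j(k)}$ in absolute value. Then
$$\Big(\frac k\Lambda\Big)^k\le\Big|\frac1N\sum_ix_i^{\otimes k}\Big|^2\le\frac1N+\Big(\frac k{2\Lambda}\Big)^k,$$
so $N\le2\Lambda^k$.

Merge the pieces with $j(k)=j$ into a set $S'_j$, and let $k$ be the largest index merged. Packing numbers are subadditive over unions, so
$$2N(S'_j,2^{-j})\le4k\Lambda^k\le(4\Lambda)^k.$$
As $2^j<4\Lambda/k$, we get $\Gamma\le4\Lambda\log(4\Lambda)\le44s_*\log(44s_*)$.

*Lower bound on $\Gamma$.* We use the weighted form of Turán's theorem [MS]. For a finitely supported prior $\mu$ on $S$ and $t<1$,
$$\mathbb P(|V|>t)\ge1/N(S,t).\tag{7}$$
To see this, give each atom $x$ an independent exponential clock of rate $\mu(x)$, and put $B_x=\{y:|\langle x,y\rangle|>t\}$. The atoms $x$ that ring first within $B_x$ form a packing. Its expected size is $\sum_x\mu(x)/\mu(B_x)$, which is at least $1/\mathbb P(|V|>t)$ by Jensen's inequality.

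Take a cover $(S_j)$ in the definition of $\Gamma$, with finite value $G$. Let $J$ be the largest index of a nonempty piece, so that $2^J\log2\le G$. Any finitely supported prior $\pi$ has $\pi(S_j)\ge2^{-(J-j+1)}$ for some $j\le J$.

Put $t=2^{-j}$. Since $J-j+1\le2^{J-j}$, we have $\pi(S_j)\ge e^{-Gt}$. Also $N(S_j,t)\le e^{Gt}/2$. Applying (7) to $\pi(\cdot\mid S_j)$ gives $\mathbb P(|V|>t)\ge2e^{-3Gt}$. By (4),
$$\mathbb E\,e^{4GV}\ge\tfrac12e^{4Gt}\cdot2e^{-3Gt}=e^{Gt}\ge2.$$
So $M_T(4G)\ge2$, that is, $s_*\le4G$. ∎

## 4. Proof of Theorem 3

Let $\Pi_D$ be the orthogonal projection in $L^2(N(0,I_d))$ onto polynomials of degree at most $D$, with $\Pi_\infty$ the identity. The Hermite expansion $\ell_v=\sum_\alpha v^\alpha H_\alpha/\alpha!$ gives
$$\mathbb E_0[\ell_u\,\Pi_D\ell_v]=\exp_D\langle u,v\rangle.$$
For a compactly supported prior $\nu$, put $A=A_D(\nu)\ge1$ and
$$f=A^{-1/2}\,\Pi_D\!\int\ell_{\sqrt s\,\theta'}\,d\nu(\theta'),\qquad U(\theta)=\int\exp_D(s\langle\theta,\theta'\rangle)\,d\nu(\theta').$$
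Then $\mathbb E_0f^2=1$ and $\mathbb E^s_\theta f=U(\theta)/\sqrt A$. So $f$ is a certificate of value $A$ for testing $0$ against $\{U\ge A\}$, and Proposition 7 applies. For finite $D$, the statistic $h=\mathsf N_{1/\sqrt\lambda}(f^2)$ has degree at most $2D$. Its coefficients are determined by the moments of $\nu$ of order at most $D$.

For (a), take $\nu=\pi$. By invariance, $U$ is constant on the orbit, so it equals $A$ there.

For (b), let $\nu$ minimize $A_D$ over the convex, weakly compact set of probability measures $\nu\le\pi/\eta$. First-order optimality gives $\int U\,d\nu'\ge A$ for every $\nu'$ in this set. If $\pi(U<A)\ge\eta$, then $\nu'=\pi(\cdot\mid U<A)$ would violate this. Hence $\pi(U<A)<\eta$, which proves the upper bound.

For the converse, the type II error of any test under $\pi$ is at least $\eta$ times its type II error under $\nu$. Apply the bound from the start of Section 2 to the minimizer $\nu$ for $D=\infty$. ∎

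## 5. Proof of Theorem 4

We need a substitute for Borell's inequality. We give a direct proof of the required case of [MOS].

**Lemma 8.** *Let $(X_j,Z_j)_{j\le m}$ be i.i.d. pairs. Suppose that $Z_j$ has law $Q$ and is generated from $X_j$ by a kernel $\mathsf K$ with $\mathsf K(x,\cdot)\ge\frac34Q$ for all $x$. For measurable $f\ge0$, put $h(X)=\mathbb E[f(Z)^2\mid X]$. Then*
$$\mathbb E[1/h(X)]\le(\mathbb Ef(Z))^{-2}.$$

*Proof.* By truncation we may assume that $f$ is bounded, and also that $\mathbb Ef>0$.

First let $m=1$, and normalize so that $\mathbb Ef^2=1$. Write $\mathsf K=\frac34Q+\frac14\mathsf K'$. The kernel $\mathsf K'$ also maps the law of $X$ to $Q$. Put $v=(\mathsf K'f^2)^{1/2}(X)$. Then $h=(3+v^2)/4$, $\mathbb Ev^2=1$ and $\mathbb Ev\ge\mathbb Ef$. The identity
$$(3+v^2)(9-8v+3v^2)-16=(v-1)^2(3v^2-2v+11)$$
shows that $1/h\le(9-8v+3v^2)/4$. Therefore
$$\mathbb E[1/h]\le3-2\,\mathbb Ef\le(\mathbb Ef)^{-2}.$$
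Cauchy–Schwarz gives $(\mathbb EF)^2\le\mathbb E[F^2h]\,\mathbb E[1/h]$. So, for all bounded $F,f\ge0$,
$$\mathbb E[F(X)^2f(Z)^2]\ge(\mathbb EF)^2(\mathbb Ef)^2.\tag{8}$$

Inequality (8) extends to every $m$ by induction: apply it to the last pair conditionally on the others, then apply the inductive hypothesis to the two partial averages.

Now take $F=1/(h+\epsilon)$. The left side of (8) is $\mathbb E[F^2h]\le\mathbb EF$, so $\mathbb EF\le(\mathbb Ef)^{-2}$. Let $\epsilon\downarrow0$. ∎

Write $V=\langle u_P,u_{P'}\rangle\in[-1,B-1]$.

**Lower bound.** With $n$ samples, the mixture likelihood ratio has second moment $\mathbb E(1+V)^n\le\mathbb E\,e^{nV}$. If $n<s_*$, this is less than 2 for some prior, so the risk exceeds $1/2$.

**Upper bound.** Assume $s_*<\infty$, and put
$$n=\lceil s_*\rceil,\quad k=\lceil2\log_2(3/\delta)\rceil,\quad a=\frac1{7B},\quad m=98B^2(k+1)n.$$
As in Section 3, $\inf_\pi\mathbb E\,e^{sV}$ is continuous and nondecreasing in $s$. So $\mathbb E\,e^{nV}\ge2$ for every prior.

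Let $Q_P=(1-a)P_0+aP$. For $|y|\le1$ we have $(1+y)^m\ge e^{my/2}-1$. Hence, for every prior,
$$\mathbb E(1+a^2V)^m\ge\mathbb E\,e^{(k+1)nV}-1\ge2^k.$$
Thus every point of the closed convex hull of $\{dQ_P^{\otimes m}/dP_0^{\otimes m}:P\in\mathcal P\}$ in $L^2(P_0^{\otimes m})$ has squared norm at least $2^k$. Normalizing the point of least norm gives $f\ge0$ with
$$\int f^2\,dP_0^{\otimes m}=1,\qquad\int f\,dQ_P^{\otimes m}\ge2^{k/2}\quad(P\in\mathcal P).$$

Independently for each $j\le m$, let $X_j$ be a new data point with probability $1/B$, and a blank symbol otherwise. Define $\mathsf K$ as follows. It keeps a data point with probability $1/7$ and otherwise draws from $P_0$. On a blank it always draws from $P_0$.

If the data have law $P$, then $Z_j\sim Q_P$. Since $Q_P\le\frac87P_0$,
$$\mathsf K(x,\cdot)\ge\tfrac67P_0\ge\tfrac34Q_P.$$
The statistic $h=\mathsf K^{\otimes m}f^2$ does not depend on $P$. It has mean 1 under $P_0$. By Lemma 8, $\mathbb E[1/h]\le2^{-k}$ under each $P\in\mathcal P$. So both errors of $\mathbf 1\{h\ge2^{k/2}\}$ are at most $2^{-k/2}$.

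By Chernoff's bound, the procedure asks for more than $2m/B=196B(k+1)n$ data points with probability at most $e^{-m/(3B)}\le2^{-k/2}$. In that case we accept the null. The total risk is at most $3\cdot2^{-k/2}\le\delta$.

**Optimality in $B$.** Let $B\ge2$. Take a single $P$ whose density equals $B$ on a set of $P_0$-measure $p$ and is constant elsewhere. As $p\to0$, we have $s_*\asymp1/(B^2p)$. The total variation distance from $P_0$ is at most $Bp$, so $n_\delta\ge1/(2Bp)$. ∎

## 6. Proof of Theorem 5

The lower bound is that of [BCG]. For the upper bound we construct a certificate at $s=1$.

Let $k=\lfloor\log_{100}d\rfloor\ge2$, let $C_k$ be the Chebyshev polynomial of degree $k$, and put
$$F(t)=1+C_k\big(2e^{t/\sqrt k}-1\big)=\sum_{j=0}^kc_je^{jt/\sqrt k}.$$
For $t\le0$ we have $0\le F(t)\le2$. All derivatives of $C_k$ at 1 are nonnegative, and $C_k''(1)=k^2(k^2-1)/3\ge k^4/4$. Since $2(e^{t/\sqrt k}-1)\ge2t/\sqrt k$, it follows that
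$$F(t)\ge\tfrac12k^3t_+^2\qquad\text{for all }t\in\mathbb R.$$
The polynomial $z\mapsto C_k(2z-1)$ has only positive roots, so its coefficients alternate in sign. Hence $\sum_j|c_j|\le1+C_k(3)\le6^k$.

Define
$$\psi(y)=\sum_{j=0}^kc_j\exp\Big(\frac{jy}{\sqrt k}-\frac{j^2}{2k}\Big),\qquad f(Y)=\frac1{\sqrt5\,d}\sum_{i=1}^d\psi(Y_i).$$
Under $N(t,1)$, the function $\psi$ has mean $F(t)$. If $t\le0$, its $j$th exponential has second moment $e^{2jt/\sqrt k+j^2/k}\le e^k$, so $\mathbb E\psi^2\le(36e)^k\le d$. Therefore, for $\theta\in(-\infty,0]^d$,
$$\mathbb E_\theta f^2\le\frac{(2d)^2+d\cdot d}{5d^2}=1.$$

The squared distance from $\theta$ to the orthant is $\sum_i(\theta_i)_+^2$. If it is at least $7d/k^3$, then $\mathbb E_\theta f\ge7/(2\sqrt5)>\sqrt2$. By Lemma 6, $M(1)\ge2$ at this separation. Theorem 1(b) gives $\mathcal R(8m)\le2^{-m}$ for every integer $m\ge1$. Since the null is a cone, rescaling yields
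$$\varepsilon_\delta^2\le56\,\lceil\log_2(1/\delta)\rceil\,\frac{\sigma^2d}{k^3}.\qquad∎$$

## 7. Scope

The characterizations above are variational, like the majorizing measure formula for Gaussian width, and evaluating them for a given set can take work. For a composite null, $M(s)$ is defined by an integral and is not reduced here to a pairwise kernel. The packing functional $\Gamma$ is shown to be sharp only up to a logarithm, whereas $\kappa$ and $W$ are sharp up to constants. The noise level is assumed known throughout.
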